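\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cV{\mathcal V}

\begin{document}

\title{Derived Morita invariance of the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
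We study how much of the fundamental group of a smooth complex projective variety is determined by the associated noncommutative space, that is, by its derived category. The group itself is known not to be a derived invariant. We prove that the fundamental groups of derived equivalent varieties become isomorphic after dividing by finitely generated, virtually abelian normal subgroups. No assumption is made on the dimension or on the canonical bundle. The proof shows that the two varieties are fibred over a common base, with derived equivalent Calabi--Yau generic fibres and with the same multiplicities. We also prove that the pro-unipotent completions are isomorphic, and that the groups are commensurable up to finite kernels if the fibres gain no holomorphic one-forms on finite covers. Examples show that finite normal subgroups do not suffice in the main theorem, and that it fails for orbifolds.
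\end{abstract}

\maketitle

\section{Introduction}

An invariant of a noncommutative space should not depend on the algebra chosen to describe that space. For K-theory and cyclic homology this is guaranteed by Morita invariance, which holds even in its derived form. For the fundamental group the situation is much less clear. Van Suijlekom and Winkel \cite{SW} attach to a suitable differential graded algebra (dga) $\Omega\mathcal A$ a group scheme $\pi^1(\Omega\mathcal A)$, the Tannaka group of its category $\mathcal C_{\rm flat}(\Omega\mathcal A)$ of flat connections. For the de Rham algebra $\Omega M$ of a manifold this is the pro-algebraic completion of $\pi_1(M)$. They prove that $\pi^1$ is a Morita invariant and ask whether it is also a \emph{derived} Morita invariant. Other approaches to the fundamental group, through coverings, can be found in \cite{SchW,WWZ}.

For de Rham algebras the answer is negative for an elementary reason (Example \ref{ex:deRham}). The question has real content in the setting where derived Morita equivalence is the very definition of isomorphism of noncommutative spaces, namely that of smooth and proper dga's (see \cite{Orl16}). A smooth complex projective variety $X$ defines such a dga $R_X$, whose perfect modules form the derived category $D(X)$ of coherent sheaves \cite{BvdB}. A derived Morita equivalence between $R_X$ and $R_Y$ gives an equivalence $D(X)\simeq D(Y)$, and one asks what this implies about $\pi_1(X)$ and $\pi_1(Y)$. Popa and Schnell \cite{PS} proved that the first Betti numbers agree. On the other hand, Bak \cite{Bak} and Schnell \cite{Sch} found a simply connected threefold that is derived equivalent to one with fundamental group $(\Z/8)^2$. To our knowledge no general bound on this failure was known. For instance, it was not excluded that a simply connected variety is derived equivalent to one whose fundamental group contains a free group of rank two.

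Our main result (Theorem \ref{thm:main}) gives such a bound. \emph{If $X$ and $Y$ are smooth complex projective varieties with $D(X)\simeq D(Y)$, then there are finitely generated, virtually abelian normal subgroups $N_X\subseteq\pi_1(X)$ and $N_Y\subseteq\pi_1(Y)$ such that}
\[
\pi_1(X)/N_X\;\cong\;\pi_1(Y)/N_Y .
\]
In particular, the quotient of $\pi_1(X)$ by its amenable radical depends only on the noncommutative space $R_X$. So do the Zariski dense representations of $\pi_1(X)$ in semisimple adjoint groups.

The proof has two parts. In Section \ref{sect:fib} we show that \emph{every} derived equivalence comes from a pair of Calabi--Yau fibrations over a common base. Our starting point is Kawamata's analysis of the support of the kernel \cite{Kaw}, by which he proved that $X$ and $Y$ are birational when $\pm K_X$ is big; see also Uehara \cite{Ueh}. Common bases have been obtained before from pluricanonical maps by Toda \cite{Toda}, and from the Albanese map by Caucci, Lombardi and Pareschi \cite{CLP}; see also Lieblich and Olsson \cite{LO}. Those constructions require pluricanonical sections or holomorphic one-forms. We construct the base from the kernel itself, and so need neither. In Section \ref{sect:pi1} we show that the two fibrations impose the same relations on the fundamental group of the base. Here we use the observation of Esnault, Levine and Wittenberg \cite{ELW} that the multiplicity of a fibre divides Euler characteristics.

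In Section \ref{sect:ab} we recover part of what is lost in the quotient. The groups $\pi_1(X)$ and $\pi_1(Y)$ are commensurable up to finite kernels, provided that finite covers of the fibres have no additional one-forms. We have not been able to remove this proviso. Without any hypothesis, we prove that the pro-unipotent completions of the two groups are isomorphic, which extends the theorem of Popa and Schnell. The examples in Section \ref{sect:ex} mark the limits of these results.

\subsubsection*{Notation}
Varieties are irreducible and defined over $\C$, and points are closed points. $D(X)$ is the bounded derived category of coherent sheaves. Functors between such categories are derived, and equivalences are exact and $\C$-linear. A \emph{Calabi--Yau variety} is a smooth projective variety with numerically trivial canonical bundle; it may be a point.

\section{Derived equivalences and Calabi--Yau fibrations}
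\label{sect:fib}

In this section we attach two fibrations over a common base to a derived equivalence. From here until the end of Section \ref{sect:ab} we fix smooth projective varieties $X$ and $Y$ and an equivalence $\Phi:D(Y)\to D(X)$. By Orlov's theorem \cite{Orl97} there is a kernel $P\in D(X\times Y)$, unique up to isomorphism, with $\Phi(\cE)=p_*(P\otimes q^*\cE)$, where $p$ and $q$ are the projections to $X$ and $Y$. We write $Z\subseteq X\times Y$ for the support of $P$.

\subsection{The support of the kernel}
The first lemma is standard (see \cite{Kaw} and \cite[Ch.~6]{Huy}). We recall its proof.

\begin{lemma}\label{lem:support}
The varieties $X$ and $Y$ have the same dimension $n$, and the kernel of $\Phi^{-1}$ also has support $Z$. Moreover:
\begin{enumerate}[(i)]
\item The projections $Z\to X$ and $Z\to Y$ are surjective and have connected fibres.
\item If $B$ is a smooth projective curve and $(u,v):B\to X\times Y$ has its image in $Z$, then $\deg u^*\omega_X=\deg v^*\omega_Y$.
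\end{enumerate}
\end{lemma}
\begin{proof}
The two adjoints of $\Phi$ have kernels $P^\vee\otimes p^*\omega_X[\dim X]$ and $P^\vee\otimes q^*\omega_Y[\dim Y]$. Both adjoints are inverse to $\Phi$, so these kernels are isomorphic. This gives the first two claims, as well as an isomorphism $P\otimes p^*\omega_X\cong P\otimes q^*\omega_Y$.

The fibre of $Z$ over $y\in Y$ is the support of $\Phi(\cO_y)$. This object has endomorphism ring $\C$, so its support is non-empty and connected. The same argument for $\Phi^{-1}$ completes the proof of (i).

In (ii), the complex $(u,v)^*P$ has support $B$, so one of its cohomology sheaves $\mathcal H$ has positive rank. Comparing degrees in $\mathcal H\otimes u^*\omega_X\cong\mathcal H\otimes v^*\omega_Y$ gives the result.
\end{proof}

In view of this lemma, $X$ and $Y$ play symmetric roles in all that follows.

\begin{definition}
Consider the bipartite graph whose vertices are the points of $X\sqcup Y$ and whose edges are the points of $Z$. Two points are \emph{linked} if they are joined by a finite path in this graph.
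\end{definition}

\begin{lemma}\label{lem:linked}
Let $B$ be a smooth projective curve and let $u,v:B\to X\sqcup Y$ be morphisms such that $u(b)$ and $v(b)$ are linked for every $b\in B$. Then $u^*\omega$ and $v^*\omega$ have the same degree, where $\omega$ is the canonical bundle of $X\sqcup Y$. In particular, $\omega$ has degree zero on every complete curve all of whose points are linked to one another.
\end{lemma}
\begin{proof}
The paths of length $k$ form a projective scheme, an iterated fibre product of copies of $Z$. The set of $b$ for which $u(b)$ and $v(b)$ are joined by such a path is therefore closed. Since $B$ is uncountable, this set is all of $B$ for some $k$. After replacing $B$ by a finite cover, we then find morphisms $u=w_0,w_1,\ldots,w_k=v$ on $B$ such that each consecutive pair defines a morphism to $Z$. By Lemma \ref{lem:support}(ii) all the $w_i^*\omega$ have the same degree. For the last statement, take $v$ constant.
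\end{proof}

\subsection{The common base}
We will use the quotient theorem of Campana and Koll\'ar in the following form (see \cite{Cam81}, \cite[Thm.~IV.4.16]{Kol} and \cite[Thm.~5.9]{Deb}).

\begin{theorem}\label{thm:quot}
Let $X$ be a normal projective variety, $T$ a projective variety and $Z\subseteq X\times T$ a closed subset whose fibres $Z_t\subseteq X$ are connected. Call two points of $X$ equivalent if they can be joined by a finite chain of sets $Z_t$. Then there are a dense open subset $X^0\subseteq X$ and a proper surjective morphism from $X^0$ to a variety, each fibre of which is an equivalence class.
\end{theorem}

\begin{theorem}\label{thm:fib}
There are dense open subsets $X^0\subseteq X$ and $Y^0\subseteq Y$, a smooth affine variety $Q$, and smooth projective surjective morphisms
\[
f:X^0\to Q,\qquad g:Y^0\to Q
\]
with connected fibres, which have the following properties.
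\begin{enumerate}[(i)]
\item The sets $Z\cap p^{-1}(X^0)$ and $Z\cap q^{-1}(Y^0)$ are equal, and lie in $X^0\times_QY^0$.
\item All fibres of $f$ and $g$ are Calabi--Yau varieties.
\item For $K=\C(Q)$ there is a $K$-linear equivalence $D(Y_K)\simeq D(X_K)$ between the generic fibres.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem \ref{thm:quot} with $T=Y$ gives a proper surjection $f:X^0\to Q$, whose fibres are classes of linked points of $X$. These are connected by Lemma \ref{lem:support}(i). Put $Z^0=Z\cap p^{-1}(X^0)$ and $Y^0=q(Z^0)$. For $y\in Y^0$ the fibre $Z_y$ meets $X^0$, so it lies in a single fibre of $f$, say over $g(y)\in Q$. It follows that $Z^0=Z\cap q^{-1}(Y^0)$. Hence $Y\setminus Y^0=q(Z\setminus Z^0)$ is closed, and $q:Z^0\to Y^0$ is proper.

The graph of $g$ is the image of $Z^0$ in $Y^0\times Q$. It is closed, and its projection to $Y^0$ is proper and bijective. As $Y^0$ is normal, this projection is an isomorphism by Zariski's main theorem. So $g$ is a morphism. It is proper and surjective, because $g\circ q=f\circ p$ is proper and surjective on $Z^0$. The fibre $g^{-1}(s)$ is the image of $Z\cap p^{-1}(f^{-1}(s))$. It is therefore connected, and its points are linked to one another. After shrinking $Q$ we may assume that $Q$ is smooth and affine and that $f$ and $g$ are smooth. This proves (i).

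The canonical bundle of a fibre of $f$ or $g$ is the restriction of $\omega_X$ or $\omega_Y$. So (ii) follows from Lemma \ref{lem:linked}.

For (iii), let $P^0$ be the restriction of $P$ to $X^0\times Y^0$. By (i) its support is proper over both factors, and restriction to these open sets commutes with the convolution of $P$ with the kernel of $\Phi^{-1}$. Hence $P^0$ is an invertible kernel, and it defines an equivalence $\Phi^0:D(Y^0)\to D(X^0)$. Let $R=\cO(Q)$. Convolution with the inverse kernel identifies $\End(P^0)$ with the endomorphism ring $\cO(X^0)=f^*R$ of the structure sheaf of the diagonal of $X^0$. So for each $t\in R$ there is a $t'\in R$ such that $f^*t'-g^*t$ acts by zero on $P^0$. This function then vanishes on $Z^0$. Since $Z^0$ lies in $X^0\times_QY^0$ and surjects onto $Q$, we get $t'=t$. Thus $\Phi^0$ is $R$-linear. The categories $D(X_K)$ and $D(Y_K)$ are obtained from $D(X^0)$ and $D(Y^0)$ by applying $-\otimes_RK$ to the morphism spaces, and (iii) follows.
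\end{proof}

We keep $f$, $g$ and $Q$ fixed from now on, and write $F_X$ and $F_Y$ for the fibres over a base point of $Q$.

\section{Invariance of the fundamental group}
\label{sect:pi1}

We now compare $\pi_1(X)$ and $\pi_1(Y)$ with $\pi_1(Q)$. The group $\pi_1(Q)$ is too large, since we removed part of the base. It has to be divided by relations coming from the missing fibres, and we must show that $X$ and $Y$ produce the same relations.

\subsection{Relations from the missing fibres}
Let $j:X^0\to X$ be the inclusion. We define
\[
N_X=\operatorname{im}\big(\pi_1(F_X)\to\pi_1(X)\big),\qquad M_X=f_*(\ker j_*)\subseteq\pi_1(Q),
\]
and similarly $N_Y$ and $M_Y$. The following is a form of Nori's lemma \cite[Lemma 1.5]{Nori}.

\begin{lemma}\label{lem:nori}
The subgroups $N_X$ and $M_X$ are normal, and $\pi_1(X)/N_X\cong\pi_1(Q)/M_X$. The group $N_X$ is finitely generated and virtually abelian.
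\end{lemma}
\begin{proof}
Topologically $f$ is a fibre bundle with connected fibres. So $f_*:\pi_1(X^0)\to\pi_1(Q)$ is surjective, and its kernel is the image of $\pi_1(F_X)$. The map $j_*$ is surjective because $X$ is smooth. Both quotients are therefore equal to $\pi_1(X^0)/(\ker f_*\cdot\ker j_*)$. By the Beauville--Bogomolov theorem \cite{Bea}, a finite \'etale cover of $F_X$ is the product of an abelian variety and a simply connected variety. This gives the last statement.
\end{proof}

Recall that $\ker j_*$ is normally generated by \emph{meridians}, one for each divisorial component of $X\setminus X^0$. A meridian can be taken to be a small circle around $b$ in a smooth, locally closed curve $B\subseteq X$, which meets $X\setminus X^0$ only at $b$, and does so transversally at a general point of the component.

\subsection{Multiplicities and Euler characteristics}
Let $B$ be a smooth curve, let $b\in B$, and put $B^*=B\setminus\{b\}$. Given a morphism $h:B^*\to Q$, the fibre product $V=X^0\times_QB^*$ is a smooth closed subvariety of $X\times B^*$. Resolving the singularities of its closure in $X\times B$, we obtain a smooth variety $\cV$ with a morphism $\cV\to X$ and a projective morphism $\pi:\cV\to B$ such that $\pi^{-1}(B^*)=V$. We call $\cV$ a \emph{model of $X$ along $h$}. We write
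\[
\pi^*(b)=\sum_i d_iD_i,\qquad m=\gcd{}_i(d_i),
\]
where the $D_i$ are the components of the special fibre. For $\cE\in D(X\times B^*)$, let $e(\cE)$ be the rank of the direct image of $\cE$ on $B^*$. This integer is additive in exact triangles, and equals the Euler characteristic of the derived restriction of $\cE$ to any fibre $X\times\{y\}$.

The next lemma is essentially due to Esnault, Levine and Wittenberg \cite{ELW}.

\begin{lemma}\label{lem:div}
If $\cE\in D(X\times B^*)$ has its support in $V$, then $m$ divides $e(\cE)$.
\end{lemma}
\begin{proof}
Every cohomology sheaf of $\cE$ has a finite filtration whose quotients are $\cO_V$-modules. So we may assume that $\cE$ is a coherent sheaf on $V$, and we extend it to a coherent sheaf on $\cV$. Write $\pi^*(b)=mD$ and $L=\cO_\cV(-D)$. Computing the rank of $\pi_*\cE$ at the point $b$, and filtering $\cO_{mD}$, we find
\[
e(\cE)=\chi(\cE\otimes\cO_{mD})=\sum_{k=0}^{m-1}\chi(\cE\otimes\cO_D\otimes L^k).
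\]
The function $k\mapsto\chi(\cE\otimes\cO_D\otimes L^k)$ is a polynomial, since $D$ is projective. It is also periodic, since $L^m$ is trivial near $D$. Hence it is constant.
\end{proof}

\begin{proposition}\label{prop:M}
We have $M_X=M_Y$.
\end{proposition}
\begin{proof}
By symmetry it suffices to show that $g_*(\gamma)\in M_X$ for every meridian $\gamma$ of $Y\setminus Y^0$. Represent $\gamma$ by a circle around $b$ in a curve $B\subseteq Y$ with $B^*\subseteq Y^0$. Let $\cV$ be a model of $X$ along $h=g|_{B^*}$.

We first show that $m=1$. Consider the complex
\[
\cE=\big(p^*\Phi(\cO_Y)^\vee\otimes P\big)\big|_{X\times B^*}.
\]
By Theorem \ref{thm:fib}(i) its support lies in $V$. For $y\in B^*$ we have
\[
e(\cE)=\chi\big(\Phi(\cO_Y),\Phi(\cO_y)\big)=\chi(\cO_Y,\cO_y)=1,
\]
where $\chi(-,-)$ is the alternating sum of the dimensions of the $\Ext$ groups. So $m=1$ by Lemma \ref{lem:div}.

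For each $i$, choose a small disc in $\cV$ transverse to $D_i$ at a general point. Its boundary $\ell_i$ is a loop in $V$, and $\pi(\ell_i)$ is freely homotopic in $B^*$ to $\gamma^{d_i}$. The image of $\ell_i$ in $X$ lies in $X^0$ and bounds a disc in $X$. Applying $f$ to this image shows that $g_*(\gamma)^{d_i}\in M_X$. The order of $g_*(\gamma)$ in $\pi_1(Q)/M_X$ thus divides every $d_i$, and so it is $1$.
\end{proof}

Write $M=M_X=M_Y$ and $\Gamma=\pi_1(Q)/M$. Lemma \ref{lem:nori} and Proposition \ref{prop:M} together prove our main result.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be smooth complex projective varieties with $D(X)\simeq D(Y)$. Then there are a group $\Gamma$ and exact sequences
\[
1\to N_X\to\pi_1(X)\to\Gamma\to1,\qquad 1\to N_Y\to\pi_1(Y)\to\Gamma\to1,
\]
in which $N_X$ and $N_Y$ are finitely generated and virtually abelian.
\end{theorem}

\subsection{The reduced fundamental group}
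The group $\Gamma$ depends on the equivalence $\Phi$. To remove this dependence, let $\Rad(G)$ denote the largest amenable normal subgroup of a group $G$. If $N\subseteq G$ is amenable and normal, then $\Rad(G/N)=\Rad(G)/N$. By Theorem \ref{thm:main}, the following is therefore well defined up to isomorphism.

\begin{definition}
Let $R$ be a dga that is derived Morita equivalent to $R_X$ for some smooth projective variety $X$. The \emph{reduced fundamental group} of $R$ is $\pi_1(X)/\Rad(\pi_1(X))$.
\end{definition}

\begin{corollary}
Suppose that $D(X)\simeq D(Y)$.
\begin{enumerate}[(i)]
\item If $X$ is simply connected, then $\pi_1(Y)$ is virtually abelian.
\item If $\pi_1(X)$ is amenable, is virtually solvable, or contains a free group of rank two, then the same holds for $\pi_1(Y)$.
\item If neither group has a non-trivial virtually abelian normal subgroup, then $\pi_1(X)\cong\pi_1(Y)$.
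\end{enumerate}
\end{corollary}
\begin{proof}
In (i) we have $\Gamma=1$, and in (iii) we have $N_X=N_Y=1$. Each property in (ii) holds for a group if and only if it holds for its quotient by a virtually abelian normal subgroup.
\end{proof}

In the language of \cite{SW} the theorem reads as follows.

\begin{corollary}\label{cor:tannaka}
Suppose that $D(X)\simeq D(Y)$.
\begin{enumerate}[(i)]
\item The full subcategories of $\mathcal C_{\rm flat}(\Omega X)$ and $\mathcal C_{\rm flat}(\Omega Y)$ of connections with trivial monodromy on $F_X$ and $F_Y$ are equivalent Tannakian categories. The group schemes $\pi^1(\Omega X)$ and $\pi^1(\Omega Y)$ have isomorphic quotients by virtually abelian closed normal subgroups.
\item For every connected semisimple group $G$ with trivial centre, the homomorphisms $\pi_1(X)\to G(\C)$ with Zariski dense image are in bijection with those from $\pi_1(Y)$.
\end{enumerate}
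\end{corollary}
\begin{proof}
Both categories in (i) are equivalent to the category of finite-dimensional representations of $\Gamma$. The normal subgroups are the Zariski closures of the images of $N_X$ and $N_Y$. In (ii), the Zariski closure of the image of $N_X$ is a virtually abelian normal subgroup of $G$, and hence trivial. So the homomorphisms in question factor through $\Gamma$.
\end{proof}

\section{The abelian and unipotent parts}
\label{sect:ab}

This section contains two refinements of Theorem \ref{thm:main}. The first retains the rational homology of the subgroups $N_X$ and $N_Y$. The second concerns the pro-unipotent completion, for which no subgroup has to be discarded.

\subsection{The contribution of the fibres}
The group $\pi_1(Q)$ acts on $H_1(F_X,\Q)$ by monodromy. Let $W_X$ be the space of coinvariants for the subgroup $M$. It is a representation of $\Gamma$.

\begin{proposition}\label{prop:split}
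There is a homomorphism $\pi_1(X)\to W_X\rtimes\Gamma$ over $\Gamma$ whose restriction to $N_X$ induces an isomorphism $H_1(N_X,\Q)\cong W_X$.
\end{proposition}
\begin{proof}
We view $W=W_X$ as a local system on $Q$. Let $\eta$ be an ample class on $X$ and let $d=\dim F_X$. For $a\in H^*(Q,W)$, integration over the fibres gives $f_*(f^*a\cdot\eta^d)=ca$, with $c=\int_{F_X}\eta^d\neq0$. So $f^*$ is injective, and the Leray spectral sequence gives an exact sequence
\[
0\to H^1(Q,W)\to H^1(X^0,f^*W)\to\Hom_{\pi_1(Q)}\big(H_1(F_X,\Q),W\big)\to0 .
\]
Lift the projection $H_1(F_X,\Q)\to W$ to a class $u\in H^1(X^0,f^*W)$. After subtracting a class from $Q$ we may assume that $f_*(u\cdot\eta^d)=0$. A cocycle representing $u$ defines a homomorphism $\pi_1(X^0)\to W\rtimes\Gamma$. We claim that it kills every meridian $\gamma$ of $X\setminus X^0$.

Represent $\gamma$ by a circle around $b$ in a curve $B\subseteq X$ with $B^*\subseteq X^0$, and let $\pi:\cV\to B$ be a model of $X$ along $f|_{B^*}$. We restrict everything to a small disc $\Delta\subseteq B$ around $b$. Since $f_*(\gamma)\in M$, the local system $W$ is constant on $\Delta^*$. The local invariant cycle theorem \cite[Cor.~6.2.9]{BBD} says that every monodromy invariant rational class on a nearby fibre extends to $\cV_\Delta$. So there is a class $\tilde u\in H^1(\cV_\Delta,W)$ that agrees with $u$ on a nearby fibre. Over $\Delta^*$ we then have $u-\tilde u=\pi^*a$ for some $a\in H^1(\Delta^*,W)$. Now $\pi_*(u\cdot\eta^d)=0$ by base change, and $\pi_*(\tilde u\cdot\eta^d)\in H^1(\Delta,W)=0$, because $\eta$ is defined on all of $\cV$. Hence $ca=0$, and $u=\tilde u$ over $\Delta^*$. The inclusion $B^*\subseteq X^0$ defines a section of $\pi$ over $B^*$, which extends over $b$ by properness. Along this section $\gamma$ bounds a disc in $\cV_\Delta$. So $u$ vanishes on $\gamma$, which proves the claim.

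The homomorphism thus descends to $\pi_1(X)$, and the composite $H_1(F_X,\Q)\to H_1(N_X,\Q)\to W$ is the projection to the coinvariants. The first map is surjective and equivariant, and the action on $H_1(N_X,\Q)$ factors through $\Gamma$. So the first map factors through $W$, and the second is an isomorphism.
\end{proof}

Let $N_X'$ be the kernel of $N_X\to H_1(N_X,\Q)$, and define $N_Y'$ in the same way.

\begin{theorem}\label{thm:comm}
There is a finitely generated free abelian group $\Lambda$ with an action of $\Gamma$ such that both $\pi_1(X)/N_X'$ and $\pi_1(Y)/N_Y'$ are isomorphic to subgroups of finite index in $\Lambda\rtimes\Gamma$.
\end{theorem}
\begin{proof}
Derived equivalent smooth projective varieties over a field have Albanese varieties that are isogenous over that field. This is the theorem of \cite{PS}, as extended by Achter, Casalaina-Martin, Honigs and Vial in the appendix of \cite{Hon}. By Theorem \ref{thm:fib}(iii) it applies to $X_K$ and $Y_K$. The isogeny spreads out over a dense open subset of $Q$, whose fundamental group surjects onto $\pi_1(Q)$. Hence $H_1(F_X,\Q)\cong H_1(F_Y,\Q)$ as representations of $\pi_1(Q)$, and we may identify $W_X$ and $W_Y$ with one representation $W$ of $\Gamma$.

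By Proposition \ref{prop:split} both quotients embed in $W\rtimes\Gamma$. They surject onto $\Gamma$ and meet $W$ in $\Gamma$-stable lattices $\Lambda_X$ and $\Lambda_Y$. Since they are finitely generated, they lie in $\Lambda\rtimes\Gamma$, where $\Lambda=\frac1k(\Lambda_X+\Lambda_Y)$ for a suitable integer $k\geq1$. Their indices are $[\Lambda:\Lambda_X]$ and $[\Lambda:\Lambda_Y]$.
\end{proof}

\begin{corollary}\label{cor:comm}
Suppose that passing to a connected finite \'etale cover does not increase the first Betti number of $F_X$ or of $F_Y$. Then $N_X'$ and $N_Y'$ are finite, so $\pi_1(X)$ and $\pi_1(Y)$ are commensurable up to finite kernels.
\end{corollary}
\begin{proof}
The group $\pi_1(F_X)$ has a free abelian subgroup of finite index, which by assumption has rank $b_1(F_X)$. Its image spans $H_1(F_X,\Q)$, so it injects. The commutator subgroup of $\pi_1(F_X)$ is therefore finite, and so is that of $N_X$. Since $N_X$ is finitely generated, $N_X'$ is finite. The same applies to $Y$.
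\end{proof}

The assumption holds for abelian varieties and for varieties with finite fundamental group. Among Calabi--Yau varieties of dimension at most two it fails only for bielliptic surfaces.

\subsection{The pro-unipotent completion}
The argument here does not use the fibrations. We recover the products of classes of degree one from the way these classes act on the total cohomology. The use of operators on cohomology as derived invariants is in the spirit of Taelman \cite{Tae}.

A based loop $\gamma$ in $\Aut^0(X)$ gives a map $S^1\times X\to X$. The pullback of $x\in H^*(X,\Q)$ along this map is $x+\theta\cdot\iota_\gamma(x)$, where $\theta$ generates $H^1(S^1,\Z)$, and $\iota_\gamma$ is a graded derivation of degree $-1$. Let $\Xi_X$ be the $\Q$-span of these derivations, and put
\[
U_X=H^1(X,\Q)\oplus\Xi_X\subseteq\End H^*(X,\Q),
\]
where $H^1$ acts by cup product. Let $v=\ch(P)\sqrt{\td(X\times Y)}$. The map $\Phi^H(y)=p_*(v\cdot q^*y)$ is an isomorphism $H^*(Y,\Q)\to H^*(X,\Q)$ \cite[Prop.~5.33]{Huy}.

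\begin{lemma}\label{lem:U}
Conjugation by $\Phi^H$ maps $U_Y$ onto $U_X$.
\end{lemma}
\begin{proof}
Let $G=\Aut^0(X)\times\Pic^0(X)$. By Rouquier's theorem (\cite[Th.~4.18]{Rou}, in the form of \cite[Lemma 3.1]{PS}) there is an isomorphism of pointed varieties $G\to\Aut^0(Y)\times\Pic^0(Y)$, written $(\varphi,L)\mapsto(\psi,L')$, such that
\[
p^*L\otimes(\varphi\times1)^*P\;\cong\;q^*L'\otimes(1\times\psi)^*P .
\]
Using Poincar\'e bundles, the two sides are the fibres of complexes $\mathcal A$ and $\mathcal B$ on $G\times X\times Y$. The $\Ext$ groups between corresponding fibres are the Hochschild cohomology groups of $X$. They have constant dimension, vanish in negative degrees, and are one-dimensional in degree zero. By base change, the lowest cohomology sheaf of the direct image of $\mathcal Hom(\mathcal A,\mathcal B)$ on $G$ is a line bundle $\mathcal L$ in degree zero. The resulting map $\mathcal L\otimes\mathcal A\to\mathcal B$ is an isomorphism on every fibre, and hence an isomorphism.

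Restrict to a based loop in $G$, on which $\mathcal L$ is topologically trivial. Compare Chern characters, multiply by $\sqrt{\td(X\times Y)}$, which is unchanged by the families of automorphisms, and take the coefficient of $\theta$. The result is
\[
(\alpha+\iota)v=(\beta+\kappa)v .
\]
Here $\iota\in\Xi_X$ and $\alpha\in H^1(X,\Z)=\pi_1(\Pic^0(X))$ are given by the two components of the loop, and $\kappa\in\Xi_Y$ and $\beta\in H^1(Y,\Z)$ by the two components of its image. The derivations act on $H^*(X\times Y,\Q)$ through their own factor. We have $p_*\kappa=0$, because $\kappa$ lowers the degree on $Y$. As $v$ is even, it follows that
\[
(\alpha+\iota)\Phi^H(y)=p_*\big((\beta+\kappa)v\cdot q^*y\big)=\Phi^H\big((\beta-\kappa)y\big).
\]
As the loop varies, the operators $\alpha+\iota$ span $U_X$ and the operators $\beta-\kappa$ span $U_Y$.
\end{proof}

The next lemma is Blanchard's classical argument with the hard Lefschetz theorem \cite{Bla}.

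\begin{lemma}\label{lem:lef}
Let $\delta$ be a graded derivation of $H^*(X,\Q)$. If $\delta$ has degree $-2$, or has degree $-1$ and vanishes on $H^1$, then $\delta=0$.
\end{lemma}
\begin{proof}
Let $\eta$ be an ample class. In the first case $0=\delta(\eta^{n+1})=(n+1)\delta(\eta)\eta^n$, so the scalar $\delta(\eta)$ vanishes. In the second case $0=\delta(\alpha\eta^n)=-n\alpha\,\delta(\eta)\eta^{n-1}$ for all $\alpha\in H^1$, so $\delta(\eta)=0$ by hard Lefschetz and Poincar\'e duality. In both cases $\delta$ commutes with multiplication by $\eta$. If $x$ is primitive of degree $k\leq n$, then $\eta^{n-k+1}\delta(x)=0$. Multiplication by $\eta^{n-k+1}$ is injective in degrees below $k$, so $\delta(x)=0$. The Lefschetz decomposition finishes the proof.
\end{proof}

\begin{theorem}\label{thm:unip}
If $D(X)\simeq D(Y)$, then the graded subalgebras of $H^*(X,\Q)$ and $H^*(Y,\Q)$ generated by $H^1$ are isomorphic. Consequently $\pi_1(X)$ and $\pi_1(Y)$ have isomorphic pro-unipotent completions over $\Q$, and $\pi^1(\Omega X)$ and $\pi^1(\Omega Y)$ have isomorphic maximal unipotent quotients.
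\end{theorem}
\begin{proof}
By Lemma \ref{lem:lef} the elements of $\Xi_X$ anticommute, and $\Xi_X$ injects into the dual of $H^1(X,\Q)$. So the anticommutator of $\alpha+\iota$ and $\alpha'+\iota'$ in $U_X$ is the scalar $\iota(\alpha')+\iota'(\alpha)$. This bilinear form has rank $2r$, where $r=\dim\Xi_X$, and its radical is
\[
J_X=\{\alpha\in H^1(X,\Q):\iota(\alpha)=0\text{ for all }\iota\in\Xi_X\}.
\]
Let $S_X$ be the algebra of operators generated by $J_X$, graded so that $J_X$ has degree one. By Lemma \ref{lem:U}, the number $r$ and the graded algebra $S_X$ are the same for $X$ and $Y$.

Evaluation at $1$ identifies $S_X$ with the subalgebra of $H^*(X,\Q)$ generated by $J_X$, and this subalgebra is killed by $\Xi_X$. Choose a basis $\iota_1,\ldots,\iota_r$ of $\Xi_X$ and classes $\alpha_1,\ldots,\alpha_r\in H^1$ with $\iota_i(\alpha_j)=\delta_{ij}$. The multiplication map
\[
\textstyle\bigwedge(\alpha_1,\ldots,\alpha_r)\otimes S_X\to H^*(X,\Q)
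\]
has as its image the subalgebra generated by $H^1$. It is injective. Indeed, suppose that $\sum_I\alpha_Is_I=0$ and that $I$ is maximal with $s_I\neq0$. Applying the $\iota_i$ with $i\in I$ gives $s_I=0$, a contradiction. This proves the first statement.

Smooth projective varieties are formal over $\Q$ \cite{DGMS,Sul}. The pro-unipotent completion of $\pi_1(X)$ is therefore determined by $H^1(X,\Q)$ and the kernel of $\bigwedge^2H^1(X,\Q)\to H^2(X,\Q)$, and the remaining statements follow.
\end{proof}

\section{Examples}
\label{sect:ex}

\subsection{De Rham algebras}
We first answer the question of \cite{SW} as it was posed.

\begin{example}\label{ex:deRham}
Let $\Sigma$ be a closed hyperbolic $3$-manifold with the rational homology of a sphere, such as the Seifert--Weber space. The span of $1$ and a volume form is a sub-dga of $\Omega\Sigma$, and its inclusion is a quasi-isomorphism. The same holds for $S^3$. So $\Omega\Sigma$ and $\Omega S^3$ are derived Morita equivalent. However, $\pi^1(\Omega S^3)$ is trivial, whereas $\pi^1(\Omega\Sigma)$ surjects onto $\mathrm{PGL}_2(\C)$, in which $\pi_1(\Sigma)$ is Zariski dense. Thus $\pi^1$ is not a derived Morita invariant of the dga on which it is defined, even up to virtually abelian subgroups.
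\end{example}

\subsection{Abelian schemes}
In the example of Bak and Schnell both fundamental groups are finite. One might therefore hope that $N_X$ and $N_Y$ can always be taken finite. This is not the case.

\begin{example}
Let $E$ be an elliptic curve, and let $\widetilde C\to C$ be a connected \'etale $S_3$-cover of a curve of genus at least two. Let $L$ be the root lattice of type $A_2$ with its action of $S_3$, and let $L^\vee$ be the weight lattice. The threefolds
\[
X=\big((L\otimes E)\times\widetilde C\big)/S_3,\qquad Y=\big((L^\vee\otimes E)\times\widetilde C\big)/S_3
\]
are dual abelian schemes over $C$, so $D(X)\simeq D(Y)$ by Mukai's theorem \cite{Muk}. Their fundamental groups are $L^{\oplus2}\rtimes\pi_1(C)$ and $(L^\vee)^{\oplus2}\rtimes\pi_1(C)$. The coinvariants of $S_3$ are zero on $L$ and equal to $L^\vee/L\cong\Z/3$ on $L^\vee$. Hence
\[
H_1(X,\Z)\cong H_1(C,\Z),\qquad H_1(Y,\Z)\cong H_1(C,\Z)\oplus(\Z/3)^2 .
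\]
The two fundamental groups are torsion free and not isomorphic, so they do not become isomorphic after dividing by finite normal subgroups. They are commensurable, in agreement with Corollary \ref{cor:comm}.
\end{example}

\subsection{Orbifolds}
Smooth projective orbifolds also define smooth and proper dga's, but Theorem \ref{thm:main} does not extend to them.

\begin{example}\label{ex:orb}
Let $C$ be a curve of genus at least two with a hyperelliptic involution, and let $\Z/2$ act diagonally on $C\times C$. The quotient has $A_1$ singularities. By the McKay correspondence \cite{BKR}, its minimal resolution $S$ is derived equivalent to the orbifold $[(C\times C)/(\Z/2)]$. The orbifold fundamental group contains $\pi_1(C)^2$ with index two. It is generated by the pairs $(c,c')$, where $c$ and $c'$ are lifts of the involution to the universal cover of $C$ that have a fixed point. By Armstrong's theorem \cite{Arm} the quotient surface, and hence $S$, is simply connected.
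\end{example}

\section{Conclusion and outlook}

We have shown that a derived equivalence between smooth projective varieties is generically an equivalence between Calabi--Yau fibrations over one base, and that it preserves the fundamental group up to the contribution of the fibres. The noncommutative space of a variety therefore has a well-defined reduced fundamental group, and a well-defined pro-unipotent fundamental group. By Example \ref{ex:orb}, the reduced group cannot be extended to all smooth and proper dga's in a way that agrees with the orbifold fundamental group.

The following questions are not settled by our methods.
\begin{enumerate}
\item Are the fundamental groups of derived equivalent varieties always commensurable up to finite kernels? A basic case is whether a simply connected Calabi--Yau threefold can be derived equivalent to a free quotient of an abelian threefold.
\item Does Theorem \ref{thm:main} hold for varieties equipped with an Azumaya algebra? The proof of Proposition \ref{prop:M} uses a vector bundle of rank one, which has no twisted analogue in general.
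\item Can the reduced fundamental group be constructed directly from the dga, without choosing a variety that represents it?
\end{enumerate}

\end{document}
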